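\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{top}

\title[Removal is not quasi-polynomial]{The removal lemma is not quasi-polynomial for $K_4$ or for the tetrahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Frankl--R\"odl theorem, on which the proof of the $(7,4)$-conjecture in groups rests, states the following. For every $\eps>0$ there is a threshold $n_0$ so that a triple system on $n\geq n_0$ elements, in which every triple lies in exactly one tetrahedron, has at most $\eps n^3$ triples. We prove that $n_0\geq \exp\exp(c\sqrt{\log(1/\eps)})$, which exceeds every quasi-polynomial function of $1/\eps$. We prove a lower bound of the same form in the graph removal lemma for $K_4$, and for every graph of chromatic number at least four.
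\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of the constants in removal lemmas. These lemmas grew out of a problem of Brown, Erd\H{o}s and S\'os \cite{BES}, whose first case is the $(6,3)$-theorem of Ruzsa and Szemer\'edi \cite{RSz}. Let $H$ be a graph on $h$ vertices. A graph on $n$ vertices is {\em $\eps$-far} from being $H$-free if it still contains $H$ after the deletion of any set of at most $\eps n^2$ edges. The graph removal lemma says that such a graph contains at least $\delta n^h$ copies of $H$, where $\delta=\delta_H(\eps)>0$. We refer to the survey \cite{CF} for its history and applications.

Frankl and R\"odl \cite{FR} proved the corresponding statement for the {\em tetrahedron} $K_4^{(3)}$, the complete 3-uniform hypergraph on four vertices. In one form it says that if $n\geq n_0(\eps)$ and every edge of a 3-uniform hypergraph on $n$ vertices lies in exactly one tetrahedron, then there are at most $\eps n^3$ edges. Solymosi \cite{So} deduced from this the next case of the Brown--Erd\H{o}s--S\'os conjecture, the $(7,4)$-conjecture, for triple systems coming from finite groups. The threshold in his proof is governed by $n_0(\eps)$.

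\medskip
How large are $1/\delta_H(\eps)$ and $n_0(\eps)$? Fox \cite{Fox} proved that $1/\delta_H(\eps)$ is at most a tower of twos of height $O(\log(1/\eps))$, and the upper bounds for hypergraphs are larger still. Bounds of such size are necessary in the regularity lemmas \cite{Go,MS}, but this gives no lower bound for removal. Ruzsa and Szemer\'edi used Behrend's progression-free sets \cite{Be} to show that
$$1/\delta_{K_3}(\eps)\geq \exp\big(c\log^2(1/\eps)\big),$$
and Alon \cite{Al} extended this to every non-bipartite $H$. For hypergraphs of higher uniformity, Rankin's sets \cite{Ra} give larger powers of the logarithm. As far as we know, all published lower bounds for the removal of a fixed graph or hypergraph are {\em quasi-polynomial}, that is, of the form $\exp(\log^{O(1)}(1/\eps))$. (Fox and Zhao \cite{FZ} have a much larger lower bound in a related problem on approximate homomorphisms.)

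Two well known consequences of triangle removal, Roth's theorem and the corners theorem, do have quasi-polynomial bounds \cite{KM,JLLOS}. One might therefore hope for such bounds in the removal lemmas themselves. We show that they fail already for $K_4$ and for $K_4^{(3)}$. To explain the idea we recall the classical example.

\medskip
\noindent
{\bf Construction:} Consider the solutions of $x+y=z$ with $x,y\in\{1,\dots,Q\}^D$. The function $|x+y-z|^2$ is a sum of three terms, each depending on two of the variables. Fix the triple of values that these terms take most often on the solutions, and join two vectors if their term has the chosen value. Every triangle of the resulting tripartite graph is a solution, so the triangle density is at most $Q^{-D}$. The edge density suffers two losses. Fixing the three values costs a factor $(DQ)^{O(1)}$. A further factor $2^{O(D)}$ is lost because $z$ ranges over a larger box than $x$ and $y$. If we work modulo $Q$ instead, this second loss is the price of fixing the $D$ carries.

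\medskip
We avoid the second loss. To control the carries it is enough to know that the $D$ equations hold approximately. We certify this by a new system of $D/2$ equations in new variables. The new system is certified by a third one, and so on. There are about $\log D$ rounds and each costs a factor $D^{O(1)}$. The new variables must not create any dependence along an edge, and this is where we need more than three vertices.

The view of Behrend's example as a cheap test of an equation comes from multiparty communication complexity. It goes back to Chandra, Furst and Lipton \cite{CFL}; explicit tests, and the passage from tests to graphs and hypergraphs, are in \cite{LPS,AS}. Our new variables are secret shares in the sense of cryptography. For graphs with at least five vertices we use Shamir's scheme \cite{Sh} and the multiplication of shares from Ben-Or, Goldwasser and Wigderson \cite{BGW}.

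\section{Main result}

\begin{theorem}\label{graphs}
Let $H$ be a graph on $h$ vertices with chromatic number at least four. There is a $c>0$ such that for every small enough $\eps>0$ there are arbitrarily large graphs, on $n$ vertices say, which are $\eps$-far from being $H$-free and contain at most
$$n^h\exp\Big(-\exp\big(c\sqrt{\log(1/\eps)}\big)\Big)$$
copies of $H$.
\end{theorem}

\begin{theorem}\label{tetra}
There are constants $c,C>0$ such that for infinitely many $n$ there is a 3-uniform hypergraph on $n$ vertices with at least
$$n^3\exp\big(-C(\log\log n)^2\big)$$
edges, each of which lies in exactly one tetrahedron. For every small enough $\eps>0$ the threshold in the Frankl--R\"odl theorem satisfies $n_0(\eps)\geq\exp\exp(c\sqrt{\log(1/\eps)})$.
\end{theorem}

The property behind Theorem \ref{graphs} is connectivity. Call a graph on at least four vertices {\em sturdy} if it is 3-edge-connected and it stays connected when the two ends of any edge are deleted. The {\em core} of $H$ is a smallest subgraph of $H$ to which $H$ has a homomorphism. It has the same chromatic number as $H$, and every homomorphism from the core to itself is an automorphism.

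\begin{theorem}\label{general}
The conclusion of Theorem \ref{graphs} holds for every graph $H$ whose core has a sturdy induced subgraph.
\end{theorem}

Every 3-connected graph is sturdy, so Theorem \ref{general} also covers some 3-chromatic graphs, for example the Petersen graph.

Theorem \ref{general} implies Theorem \ref{graphs} by standard facts about critical graphs. Let $\Gamma$ be a minimal induced subgraph of the core which is not 3-colourable. Suppose that a cut of $\Gamma$ has at most two edges. Colour the two sides separately. Each edge of the cut rules out one of the three cyclic shifts of the colours on one side, so some shift gives a 3-colouring of $\Gamma$. Similarly, if the ends of an edge $pq$ separate $\Gamma$, we can colour each piece together with $p$ and $q$, and permute the colours so that they agree on $p$ and $q$. Both are impossible, so $\Gamma$ is sturdy.

\subsection{Systems and conditions}
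From now on $\Gamma$ is a sturdy graph or the tetrahedron. It has $k$ vertices, and its edges have size $r\in\{2,3\}$. Implied constants depend on $\Gamma$ only. We fix an integer $N$, large enough in terms of $\Gamma$, and put
$$K=N^6,\qquad R=\{iK-j:\ 0\leq i,j\leq 3\}.$$
We write $\{\theta\}$ for the fractional part of $\theta$ and $\|\theta\|$ for its distance from the nearest integer.

A {\em system} is a family $X=(X_v)_{v\in V(\Gamma)}$ of random variables, with finitely many values and rational probabilities, such that for every edge $e$ the variables $X_v$, $v\in e$, are independent. Let $\Omega_v$ be the set of values which $X_v$ takes with positive probability. A {\em point} is any element $x$ of $\prod_v\Omega_v$. Note that a point need not be a possible value of $X$.

An {\em extension} of $X$ is a system of the form $((X_v,Y_v))_v$. Functions of the old points are regarded as functions of the new points too. We will obtain all extensions from the following observation.
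\begin{itemize}
\item[(E)] Suppose that, conditionally on $X$, the variables $Y_v$, $v\in e$, are independent for every edge $e$, and that the conditional distribution of $Y_v$ depends only on $X_v$. Then $((X_v,Y_v))_v$ is a system.
\end{itemize}

A {\em labelling} $\lambda$ assigns to every edge $e$ a function $\lambda_e$ of the coordinates $x_v$, $v\in e$. Its {\em size} is the number of values of the vector $\lambda(x)=(\lambda_e(x))_e$. A point $x$ {\em passes} $\lambda$ if $\lambda(X)=\lambda(x)$ with positive probability. Labellings will be used as follows. Suppose that a function $S$ with values in $\Z_Q$ is a sum of terms, each depending on the coordinates of a single edge. To {\em record} $S$ is to include in each $\lambda_e$ the sum of the terms assigned to $e$. This multiplies the size by at most $Q^{O(1)}$. At a point which passes, $S$ then takes one of the possible values of $S(X)$.

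A {\em condition} is a statement about a point of the form
$$\sum_{v\in U}\varphi_v(x_v)\in R,$$
where $U$ is a set of $r+1$ vertices and $\varphi_v:\Omega_v\to\{0,\dots,K-1\}$. It is {\em valid} if $X$ satisfies it with probability one. Theorems \ref{tetra} and \ref{general} follow by iterating the next statement.

\begin{theorem}[Halving]\label{halving}
There is a constant $C_0=C_0(\Gamma)$ with the following property. Suppose that we are given a system and $D$ valid conditions, where $C_0\leq D\leq N$. Then there is an extension, with a labelling of size at most $N^{C_0}$ and with at most $D/2$ valid conditions, such that every point which passes the labelling and satisfies the new conditions also satisfies the old ones.
\end{theorem}

\subsection{Three tools}
The first tool turns an equation into a condition. For $u\in\Z_Q$ let $\tp(u)=\lfloor K\{u/Q\}\rfloor$. We apply $\tp$ to vectors coordinatewise.

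\begin{lemma}\label{round}
Let $u_1,\dots,u_j\in\Z_Q$, where $j\leq4$, and let $f$ be an integer with $0\leq f<Q/K$. If $\sum u_i=f$ in $\Z_Q$, then $\sum\tp(u_i)\in R$. Conversely, if $\sum\tp(u_i)\in R$, then $\|(\sum u_i-f)/Q\|\leq5/K$.
\end{lemma}

\begin{proof}
The number $K\sum\{u_i/Q\}$ exceeds $\sum\tp(u_i)$ by an amount in $[0,4)$. If the equation holds, this number lies in $[aK,aK+1)$ for some $a\in\{0,1,2,3\}$, which gives the first statement. If $\sum\tp(u_i)\in R$, it is within $4$ of a multiple of $K$, which gives the second.
\end{proof}

We call $\sum\tp(u_i)\in R$ the {\em rounding} of the equation $\sum u_i=f$. It is important that the rounding does not involve $f$.

The second tool is a modular form of Behrend's argument. With a few sums of squares it makes many approximate equations exact.

\begin{lemma}\label{exact}
Let $d,z_0,\dots,z_m\in\Z_Q^{D}$, where $m\geq 1$, $mD\leq N$ and $Q\leq N^J$. Write $z^{(j)}=\tp(N^jz)$ and
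$$S_j=\sum_{i=1}^m\big|z_i^{(j)}-z_{i-1}^{(j)}-d^{(j)}\big|^2\qquad(0\leq j\leq J).$$
Then $z_i-z_{i-1}=d$ for all $1\leq i\leq m$ if and only if both of the following hold.
\begin{itemize}
\item[(a)] Every coordinate $\theta$ of every vector $(z_i-z_{i-1}-d)/Q$ has $\|\theta\|\leq5/K$.
\item[(b)] Every $S_j$ is congruent modulo $K$ to one of $0,1,\dots,N$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $S_j$ is a sum of at most $N$ squares, one for each $\theta$. The integer which is squared is congruent modulo $K$ to $KN^j\theta+\rho$, where $-1<\rho<2$. If the equations hold, it is congruent to $0$ or $1$, so (a) and (b) hold.

Now assume (a) and (b). We show by induction that $\|N^j\theta\|\leq N^2/K$ for every $\theta$ and every $j\leq J$. For $j=0$ this follows from (a). Suppose that it holds for $j$. Then the squared integers have representatives modulo $K$ of absolute value at most $N^2+2$. The sum of the squares of these representatives is at most $N(N^2+2)^2<K$, so by (b) it is at most $N$. Hence
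$$\|N^j\theta\|\leq(\sqrt N+2)/K\leq N/K,$$
and so $\|N^{j+1}\theta\|\leq N^2/K$.

Since $N^3/K<1/2$, we have $\|N^{j+1}\theta\|=N\|N^j\theta\|$ at every step. Therefore $\|\theta\|<N^{-J}\leq1/Q$. But $\theta$ is a multiple of $1/Q$, so $\|\theta\|=0$.
\end{proof}

The sums $S_j$ can be recorded along a cycle. Indeed, dropping the superscripts,
\begin{equation}\label{split}
S_j=2\,d\cdot z_0+\sum_{i=1}^m|z_i-z_{i-1}|^2+\big(m|d|^2-2\,d\cdot z_m\big),
\end{equation}
and each term involves two consecutive members of the cyclic sequence $d,z_0,\dots,z_m$. For an equation $u_1+u_2+u_3=0$ we take $m=1$ and $(d,z_0,z_1)=(u_1,u_2,-u_3)$. Our moduli will always be $N^{O(1)}$. Thus $J=O(1)$, and recording all the $S_j$ modulo $K$ costs a factor $N^{O(1)}$.

The third tool tests $L$ statements by a single product. It is an instance of Kronecker substitution.

\begin{lemma}\label{pack}
Let $L$ be a constant, and let $R_1,\dots,R_L$ be sets of at most $32$ integers of absolute value at most $2N^7$. Put $W=\{0,\dots,N^7\}^L$. There are an integer $Q=N^{O_L(1)}$, a set $A\subset\Z_Q$ and functions $f,g:W\to\Z$, with $0\leq f<Q/K$, such that the following holds. For any list of at most $N$ pairs $(s,t)\in W\times W$, the sum of $f(s)g(t)$ over the list lies in $A$ modulo $Q$ if and only if $s_i+t_i\in R_i$ for every pair in the list and every $i$.
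\end{lemma}

\begin{proof}
Let $T=65L$. Expanding in the monomials $s_i^j$, $0\leq j\leq64$, we can write
$$\sum_{i=1}^L\ \prod_{\rho\in R_i}(s_i+t_i-\rho)^2=\sum_{\tau=0}^{T-1}f_\tau(s)g_\tau(t),$$
where $f_\tau$ and $g_\tau$ take integer values, $0\leq f_\tau\leq B$ and $|g_\tau|\leq B$ with $B=N^{512}$. Put $M=4KNT^2B^2$, $Q=M^T$ and
$$f=\sum_\tau f_\tau M^\tau,\qquad g=\sum_\tau g_\tau M^{T-1-\tau}.$$
Then $0\leq f\leq TBM^{T-1}<Q/K$.

In $fg/Q$ the term containing $f_\tau g_{\tau'}$ is an integer if $\tau>\tau'$, and has absolute value at most $B^2/M^2$ if $\tau<\tau'$. So the sum of $f(s)g(t)/Q$ over the list is congruent modulo $1$ to $\sigma/M$, up to an error of at most $1/(4M)$, where $\sigma$ is the sum of $\sum_\tau f_\tau(s)g_\tau(t)$ over the list. The integer $\sigma$ is a sum of squares, it is at most $M/4$, and it vanishes exactly when all the statements $s_i+t_i\in R_i$ hold. We can therefore take $A=\{a:\|a/Q\|\leq1/(4M)\}$.
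\end{proof}

\subsection{Proof of the halving theorem}
There are three cases. In each of them we split the conditions into {\em batches} of a constant size $L$. An incomplete batch is filled up by repeating a condition. The random choices for different batches are made independently, given $X$.

In the last two cases we also need distinct primes $p_1,\dots,p_L$ between $4K$ and $N^7$. They exist by Bertrand's postulate, as $N$ is large. Put $P=p_1\cdots p_L$. The sum $\ell$ in a condition differs from each element of $R$ by less than $4K$. Hence $\ell\in R$ if and only if $\ell$ is congruent to an element of $R$ modulo $p_i$.

\medskip
\noindent
{\bf Case 1: the tetrahedron.} Let the vertices be $1,2,3,4$, and let $L=4$. Consider a batch. If its $i$-th condition is $\varphi_1+\varphi_2+\varphi_3+\varphi_4\in R$, put $s_i=\varphi_1+\varphi_2$ and $t_i=\varphi_3+\varphi_4$. Thus $s$ depends on $x_1,x_2$, and $t$ depends on $x_3,x_4$. Take $Q,A,f,g$ from Lemma \ref{pack} with every $R_i=R$. Choose a uniformly random solution in $\Z_Q$ of
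\begin{equation}\label{t}
w_1+w_2+w_3+w_4=f(s),
\end{equation}
and give $w_v$ to the vertex $v$. Conditionally on $X$, any three of the $w_v$ are uniform and independent, so (E) applies. The new conditions are the roundings of the equations \eqref{t}. They are valid, and their number is $\lceil D/4\rceil\leq D/2$.

We record the sum of $g(t)(w_1+w_2+w_3+w_4)$ over all batches. Each term $g(t)w_v$ depends on at most three vertices. We also record the sums $S_j$ of Lemma \ref{exact} for
$$d=w_3,\qquad z_0=w_4,\qquad z_1=f(s)-w_1-w_2,$$
regarded as vectors indexed by the batches. Any two of these vectors together depend on at most three vertices, so this is possible by \eqref{split}. The labelling has size $N^{O(1)}$.

Suppose that a point passes and satisfies the new conditions. By Lemmas \ref{round} and \ref{exact} it satisfies \eqref{t} in every batch. So the first recorded sum equals $\sum f(s)g(t)$ at this point. It lies in $A$, because the point passes and the old conditions are valid. By Lemma \ref{pack} the point satisfies the old conditions.

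\medskip
\noindent
{\bf Case 2: $K_4$.} This is the only sturdy graph on four vertices. Let $L=12$. Sort the conditions into four types according to the triple of vertices they involve, and form the batches within each type. There are at most $D/12+4$ batches. We describe the construction for the type $\{a,b,c\}$. The fourth vertex, which we call $o$, serves as a helper.

Consider a batch, and let $\ell_i$ be the sum in its $i$-th condition. By the Chinese remainder theorem there are functions $\beta_v:\Omega_v\to\Z_P$ such that $\beta_a+\beta_b+\beta_c\equiv\ell_i\pmod{p_i}$ for every $i$. Choose $y_b,y_c\in\Z_P$ uniformly and independently, and define $y_a,y_o\in\Z_P$ by
\begin{align}
(y_a-\beta_a)+(y_b-\beta_b)+(y_c-\beta_c)&=0,\label{k1}\\
y_o-y_b+y_c&=0.\label{k2}
\end{align}
Since $P$ is odd, any two of the four variables $y_v$ are uniform and independent, conditionally on $X$.

Let $s_i$ and $t_i$ be the least non-negative residues of $y_b+y_c$ and $y_a$ modulo $p_i$. Let $R_i$ be the set of integers in $[0,2p_i)$ which are congruent modulo $p_i$ to an element of $R$. Then $|R_i|\leq 32$. Whenever \eqref{k1} holds, the $i$-th condition is equivalent to $s_i+t_i\in R_i$. Take $Q,A,f,g$ from Lemma \ref{pack}, and choose a uniformly random solution in $\Z_Q$ of
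\begin{equation}\label{k3}
w_o+w_b+w_c=f(s).
\end{equation}
Give every vertex the variables bearing its name. Two applications of (E) show that this is an extension. The new conditions are the roundings of \eqref{k1}, \eqref{k2} and \eqref{k3}. They are valid, and there are at most $D/4+12\leq D/2$ of them when $D\geq48$.

For each type we regard the variables as vectors indexed by the batches of that type, and we record the following.
\begin{itemize}
\item[1.] The sums $S_j$ for \eqref{k1}, on the triangle $abc$, and for \eqref{k2}, on the triangle $obc$.
\item[2.] The sums $S_j$ for \eqref{k3}, with $d=w_o$, $z_0=w_c$ and $z_1=f(s)-w_b$, modified in one way. The three terms in \eqref{split} are assigned to the edges $oc$, $bc$ and $ob$. The edge $bc$ computes $s$ from $y_b+y_c$. The edge $ob$ computes it from $2y_b-y_o$ instead.
\item[3.] The sum of $g(t)(w_o+w_b+w_c)$ over the batches. As $t$ depends only on $y_a$, this uses the edges $ao$, $ab$ and $ac$.
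\end{itemize}
The modification in item 2 changes nothing at a point satisfying \eqref{k2}, and in particular at a possible value of the extended system. The labelling has size $N^{O(1)}$.

Suppose that a point passes and satisfies the new conditions. By item 1 and Lemmas \ref{round} and \ref{exact}, it satisfies \eqref{k1} and \eqref{k2}. So item 2 records the true sums $S_j$, and the same lemmas give \eqref{k3}. Now item 3 and Lemma \ref{pack} show that $s_i+t_i\in R_i$ in every batch. By \eqref{k1} these are the old conditions.

\medskip
\noindent
{\bf Case 3: sturdy graphs with $k\geq5$.} Call an equation {\em separable} if it has the form $\sum_v\beta_v(x_v)=0$, with arbitrary functions $\beta_v$. We first replace the conditions by separable equations, and then replace these by equations along cycles.

Name five of the vertices $1,\dots,5$, and write $R=\{\rho_1,\dots,\rho_{16}\}$. Consider a condition $\ell\in R$, and let $p$ be the prime corresponding to its position in its batch. Choose polynomials $F_0,\dots,F_{16}$ of degree at most two over $\Z_p$, uniformly and independently, subject to
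$$F_0(0)=\ell,\qquad F_j(0)=(\ell-\rho_1)\cdots(\ell-\rho_j)\quad(1\leq j\leq 16).$$
Give the values $u_{j,v}=F_j(v)$ to the vertex $v\in\{1,\dots,5\}$. Conditionally on $X$, the values given to any two vertices are uniform and independent, so (E) applies.

By interpolation there are $\mu_1,\dots,\mu_5\in\Z_p$ such that $F(0)=\sum_v\mu_vF(v)$ whenever $\deg F\leq4$. For each $j$, two linear equations express that $u_{j,1},\dots,u_{j,5}$ are the values of a polynomial of degree at most two. To these $34$ equations we add the following $18$:
\begin{align*}
\sum_v\mu_vu_{0,v}&=\ell, &
\sum_v\mu_vu_{1,v}&=\sum_v\mu_v(u_{0,v}-\rho_1),\\
\sum_v\mu_vu_{16,v}&=0, &
\sum_v\mu_vu_{j,v}&=\sum_v\mu_vu_{j-1,v}(u_{0,v}-\rho_j)\quad(2\leq j\leq16).
\end{align*}
All $52$ equations are separable and hold with probability one. Conversely, a product of two quadratics has degree at most four, so at any point they imply $\prod_j(\ell-\rho_j)\equiv0\pmod p$, that is, $\ell\in R$. By the Chinese remainder theorem, the equations of a whole batch are equivalent to $52$ separable equations over $\Z_P$. From now on $X$ denotes the extended system.

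\medskip
Let $I$ be the set of {\em marked cycles}, that is, cycles of $\Gamma$ with three distinguished vertices. For each $\iota\in I$ fix a listing $v_*,v_0,\dots,v_m$ of its vertices in cyclic order. A {\em progression} on $\iota$ is an assignment of values $y_{\iota,v}\in\Z_P$ to these vertices such that
\begin{equation}\label{prog}
y_{\iota,v_i}-y_{\iota,v_{i-1}}-y_{\iota,v_*}=0\qquad(1\leq i\leq m).
\end{equation}
The values have the form $d,z,z+d,\dots,z+md$. All prime factors of $P$ exceed $k$, so the determinant of any two of these linear forms in $z,d$ is a unit of $\Z_P$. This has two consequences. The values at any two vertices can be prescribed arbitrarily. Also, there are coefficients $\gamma_{\iota,v}$, which are units at the three marked vertices and zero elsewhere, such that $\sum_v\gamma_{\iota,v}y_{\iota,v}=0$ for every progression on $\iota$.

A {\em family} $y$ consists of one progression on every $\iota\in I$. Let $y^v$ be the list of its values at $v$, and put
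$$\sigma_v(y^v)=\sum_\iota\gamma_{\iota,v}y_{\iota,v}.$$
The coordinates of the vector $\sigma(y)=(\sigma_v(y^v))_v$ sum to zero. Every vertex is marked on some cycle, so each $\sigma_v$ maps onto $\Z_P$. The next claim is the only place where sturdiness is needed.

\begin{claim}\label{route}
Let $\beta\in\Z_P^{V(\Gamma)}$ have sum zero, and let $pq$ be an edge. Let $\xi$ and $\zeta$ be lists with $\sigma_p(\xi)=\beta_p$ and $\sigma_q(\zeta)=\beta_q$. Then the number of families with $\sigma(y)=\beta$, $y^p=\xi$ and $y^q=\zeta$ is positive, and it does not depend on $\xi$ and $\zeta$.
\end{claim}

\begin{proof}
We first show that every edge $ab$ of the connected graph $\Gamma'=\Gamma-\{p,q\}$ lies on a cycle of $\Gamma$ which misses at least one of $p,q$. Otherwise $ab$ is a bridge of $\Gamma'$, and neither $p$ nor $q$ has neighbours on both sides of this bridge. Put each of $p,q$ on the side of its neighbours. We obtain a cut of $\Gamma$ with no edges other than $ab$ and possibly $pq$, contrary to 3-edge-connectivity.

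Take such a cycle, and mark $a$, $b$ and a third vertex $w$. If $p$ or $q$ is on the cycle, let $w$ be that vertex. Given $\alpha\in\Z_P$, take the progression on this marked cycle $\iota$ with $y_{\iota,w}=0$ and $\gamma_{\iota,a}y_{\iota,a}=\alpha$, and take all other progressions to be zero. This family vanishes at $p$ and $q$. Its image under $\sigma$ is $\alpha$ at $a$, $-\alpha$ at $b$, and zero elsewhere. As $\Gamma'$ is connected, sums of these images give every vector with sum zero which vanishes at $p$ and $q$.

Now choose any family $y$ with $y^p=\xi$ and $y^q=\zeta$. This is possible because at most two values are prescribed on each marked cycle. The vector $\beta-\sigma(y)$ has sum zero and vanishes at $p$ and $q$. So we can correct $y$ to have $\sigma(y)=\beta$ without changing $y^p$ and $y^q$. Finally, the non-empty fibres of the homomorphism $y\mapsto(\sigma(y),y^p,y^q)$ all have the same size.
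\end{proof}

For each of our separable equations $\sum_v\beta_v(x_v)=0$ over $\Z_P$, choose independently a uniformly random family with $\sigma(y)=(\beta_v(X_v))_v$, and give $y^v$ to the vertex $v$. Let $pq$ be an edge. By Claim \ref{route}, conditionally on $X$ the pair $(y^p,y^q)$ is uniform on a product of two sets, the first determined by $X_p$ and the second by $X_q$. So (E) applies.

Every possible value of the extended variable at $v$ satisfies $\sigma_v(y^v)=\beta_v(x_v)$. Hence this identity holds at every point. A point which satisfies all the equations \eqref{prog} therefore satisfies the separable equations, and so it satisfies the old conditions.

The new conditions are the roundings of the equations \eqref{prog}. They are valid. If $L=208k|I|$ and $D\geq L$, their number is at most
$$52\lceil D/L\rceil\cdot k|I|\leq D/2.$$
For each $\iota$ we regard the values $y_{\iota,v}$ as vectors indexed by the separable equations, and we record the sums $S_j$ of Lemma \ref{exact} on the edges of the cycle, using \eqref{split}. The labelling has size $N^{O(1)}$. By Lemmas \ref{round} and \ref{exact}, a point which passes and satisfies the new conditions satisfies \eqref{prog}. This completes the proof of Theorem \ref{halving}. \qed

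\subsection{The constructions}
Fix a set $U$ of $r+1$ vertices of $\Gamma$. Choose vectors $X_v\in\Z_K^N$, $v\in V(\Gamma)$, uniformly at random subject to
\begin{equation}\label{start}
\sum_{v\in U}X_v=0.
\end{equation}
Any $r$ of these vectors are uniform and independent, so they form a system. The roundings of the $N$ coordinates of \eqref{start} are valid conditions. Independent uniform vectors satisfy all of them with probability at most $(4/K)^N\leq2^{-N}$.

Apply Theorem \ref{halving} repeatedly until fewer than $C_0$ conditions remain. This takes at most $\log_2N$ rounds. Combine the labellings of all rounds. In addition, include each value $\varphi_v(x_v)$ occurring in the remaining conditions in the label of some edge containing $v$. We obtain a system, again denoted by $X$, and a labelling $\lambda$ of size at most $\exp(O(\log^2N))$.

A point which passes $\lambda$ satisfies the remaining conditions. Going back through the rounds, it satisfies the conditions of every round, including the first $N$ conditions. Let $\lambda^*$ be the most likely value of $\lambda(X)$. Let $X'$ have independent coordinates, with $X'_v$ distributed as $X_v$. Then for some $C_1=C_1(\Gamma)$,
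\begin{equation}\label{gap}
\Pr\big(\lambda(X)=\lambda^*\big)\geq\eta:=\exp(-C_1\log^2N),\qquad
\Pr\big(\lambda(X')=\lambda^*\big)\leq2^{-N}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}]
The use of the core follows Alon \cite{Al}. Let $H_0$ be the core of $H$, let $\psi:H\to H_0$ be a homomorphism, and let $\Gamma$ be a sturdy induced subgraph of $H_0$. Take disjoint sets $V_v$, $v\in V(H_0)$, of a common size $M$, which is large and divisible by the denominators of all probabilities in the system. For $v\in V(\Gamma)$ choose a map $\pi_v:V_v\to\Omega_v$ which takes the uniform distribution to the distribution of $X_v$.

Define a graph $G$ on the union of these sets as follows. For an edge $uv$ of $\Gamma$, join $a\in V_u$ to $b\in V_v$ if $\lambda_{uv}(\pi_u(a),\pi_v(b))=\lambda^*_{uv}$. For every other edge $uv$ of $H_0$, join $V_u$ completely to $V_v$. The number of vertices is $n\leq hM$.

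A copy of $H$ in $G$ contains a copy of $H_0$. Projecting this copy to the index set of the parts gives a homomorphism from $H_0$ to itself, hence an automorphism. So the copy contains a copy of $\Gamma$ whose vertex $v$ lies in $V_v$ for every $v$. By \eqref{gap} there are at most $2^{-N}M^k$ such copies of $\Gamma$. Therefore $G$ has at most $h^h2^{-N}n^h$ copies of $H$.

Next we define a random map from $V(H)$ to $V(G)$. Sample $X$. Send each vertex $w$, independently, to a uniform element of $\pi_{\psi(w)}^{-1}(X_{\psi(w)})$ if $\psi(w)\in V(\Gamma)$, and to a uniform element of $V_{\psi(w)}$ otherwise. By \eqref{gap} this map is a homomorphism with probability at least $\eta$. If $M$ is large, it fails to be injective with probability less than $\eta/2$.

Since $X$ is a system and $\Gamma$ is induced, the image of any edge $ww'$ of $H$ is uniform in $V_{\psi(w)}\times V_{\psi(w')}$. So the map uses an edge from a given set of at most $\eps n^2$ edges with probability at most $h^2\eps n^2/M^2\leq h^4\eps$. It follows that $G$ is $\eps$-far from being $H$-free whenever $\eps\leq\eta/(2h^4)$.

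Given a small $\eps$, take
\begin{equation}\label{choice}
N=\Big\lfloor\exp\sqrt{\log(1/\eps)/(2C_1)}\Big\rfloor.
\end{equation}
Then $\eta\geq\sqrt\eps\geq2h^4\eps$, and $h^h2^{-N}\leq\exp(-\exp(c\sqrt{\log(1/\eps)}))$ for a suitable $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tetra}]
Let $\Gamma$ be the tetrahedron. Before choosing $\lambda^*$, record also the sums $S_j$ for the equation \eqref{start}, taking $Q=K$ and letting $d,z_0,z_1$ be the initial vectors $x_3$, $x_4$ and $-x_1-x_2$. Then \eqref{gap} still holds, with a larger $C_1$.

All four sets $\Omega_v$ are copies of one set $\Omega$, the product of $\Z_K^N$ with a number of cyclic groups. Let $\Lambda\subset\Omega^4$ be the set of solutions of \eqref{start} and of the equations \eqref{t} of all rounds. The right side of \eqref{t} depends only on the variables of earlier rounds. So any three coordinates extend to exactly one element of $\Lambda$, and $X$ is uniform on $\Lambda$. A point which passes $\lambda$ satisfies all the equations \eqref{t}, as we saw in Case 1. It also satisfies \eqref{start}, by Lemmas \ref{round} and \ref{exact}. Hence it lies in $\Lambda$.

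Take four disjoint copies of $\Omega$ as vertex classes. The edges are the triples contained in the elements $x\in\Lambda$ with $\lambda(x)=\lambda^*$. A tetrahedron of this hypergraph is a point with label vector $\lambda^*$, so it lies in $\Lambda$. Thus every edge lies in exactly one tetrahedron. There are $n=4|\Omega|\geq e^N$ vertices and at least $4\eta|\Omega|^3=\eta n^3/16$ edges. Since $\log N\leq\log\log n$, the first statement follows. With $N$ as in \eqref{choice} we have $\eta/16>\eps$ for small $\eps$, so $n_0(\eps)>n\geq e^N$. This gives the second statement.
\end{proof}

The set $\Lambda$ in the last proof is a three-dimensional permutation in the sense of \cite{LPS}, and the labels determine whether a point belongs to it. So its communication complexity in the four-player number-on-the-forehead model is $O((\log\log n)^2)$.

Theorem \ref{tetra} shows that the reduction to the Frankl--R\"odl theorem in \cite{So} cannot by itself give a quasi-polynomial threshold for the $(7,4)$-problem in groups. Our examples say nothing against the $(7,4)$-conjecture itself, and they do not improve the Ruzsa--Szemer\'edi bound for triangles. In Case 2 the helper $o$ cannot be merged with $a$, because the merged vertex would know $y_a$ and $y_o$, and these depend jointly on $y_b$. Among complete graphs, one case remains.

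\begin{problem}
Is $1/\delta_{K_3}(\eps)$ bounded by a quasi-polynomial function of $1/\eps$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, Testing subgraphs in large graphs, {\em Random Structures Algorithms} 21 (2002), 359--370.

\bibitem{AS} N. Alon and A. Shraibman, Algorithmic number on the forehead protocols yielding dense Ruzsa--Szemer\'edi graphs and hypergraphs, arXiv:2001.00387.

\bibitem{Be} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, {\em Proc. Nat. Acad. Sci. U.S.A.} 32 (1946), 331--332.

\bibitem{BGW} M. Ben-Or, S. Goldwasser and A. Wigderson, Completeness theorems for non-cryptographic fault-tolerant distributed computation, {\em Proc. 20th STOC} (1988), 1--10.

\bibitem{BES} W. G. Brown, P. Erd\H{o}s and V. T. S\'os, Some extremal problems on $r$-graphs, in {\em New Directions in the Theory of Graphs}, Academic Press, 1973, 53--63.

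\bibitem{CFL} A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party protocols, {\em Proc. 15th STOC} (1983), 94--99.

\bibitem{CF} D. Conlon and J. Fox, Graph removal lemmas, in {\em Surveys in Combinatorics 2013}, Cambridge University Press, 2013, 1--49.

\bibitem{Fox} J. Fox, A new proof of the graph removal lemma, {\em Ann. of Math.} 174 (2011), 561--579.

\bibitem{FZ} J. Fox and Y. Zhao, Removal lemmas and approximate homomorphisms, {\em Combin. Probab. Comput.} 31 (2022), 721--736.

\bibitem{FR} P. Frankl and V. R\"odl, Extremal problems on set systems, {\em Random Structures Algorithms} 20 (2002), 131--164.

\bibitem{Go} W. T. Gowers, Lower bounds of tower type for Szemer\'edi's uniformity lemma, {\em Geom. Funct. Anal.} 7 (1997), 322--337.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, Quasipolynomial bounds for the corners theorem, arXiv:2504.07006.

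\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, {\em Proc. 64th FOCS} (2023), 933--973.

\bibitem{LPS} N. Linial, T. Pitassi and A. Shraibman, On the communication complexity of high-dimensional permutations, {\em Proc. 10th ITCS} (2019), 54:1--54:20.

\bibitem{MS} G. Moshkovitz and A. Shapira, A tight bound for hypergraph regularity, {\em Geom. Funct. Anal.} 29 (2019), 1531--1578.

\bibitem{Ra} R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, {\em Proc. Roy. Soc. Edinburgh Sect. A} 65 (1960/61), 332--344.

\bibitem{RSz} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, in {\em Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, 1978, 939--945.

\bibitem{Sh} A. Shamir, How to share a secret, {\em Comm. ACM} 22 (1979), 612--613.

\bibitem{So} J. Solymosi, The $(7,4)$-conjecture in finite groups, {\em Combin. Probab. Comput.} 24 (2015), 680--686.

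\end{thebibliography}

\end{document}
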